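\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[matrix,arrow]{xy}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\oscr}{\mathscr{O}}
\newcommand{\ohat}{\hat{\mathscr{O}}}
\newcommand{\FL}{\mathcal{FL}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\kk}{\mathfrak{k}}

\title{Morphisms between Shimura varieties at infinite level}
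\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using geometric Sen theory, we prove a superrigidity theorem for Shimura
varieties of infinite level at $p$. If the group of the source has no compact
real factor and no factor $\SL_2/\Q$, every morphism to another Shimura variety
of infinite level comes from a homomorphism of algebraic groups over $\Q$ and a
Hecke operator. The same holds between compactified modular curves. It can fail
when there is a compact factor.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The starting point of this article is the work of Pan \cite{Pan} and Pilloni
\cite{Pil} on the perfectoid modular curve, extended to all Shimura varieties by
Rodr\'iguez Camargo \cite{RC1,RC2}. These authors study the sheaves
$\oscr^{sm}\subseteq\oscr^{la}\subseteq\ohat$ of smooth, locally analytic and
arbitrary functions at infinite level. They show that locally analytic functions
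satisfy a differential equation given by the Hodge--Tate period map.

Their constructions use the group action, and nothing forces a morphism of
perfectoid spaces to respect it. For the perfectoid covers of abelian varieties,
Heuer \cite{Heu} has found that many morphisms do not come from finite level. We
show that Shimura varieties behave differently. We determine the morphisms
between them without assuming any equivariance, analyticity or dominance.

Here is the setting. Put $C=\C_p$ and fix an isomorphism $C\simeq\C$. Let $(G,D)$
be a connected Shimura datum. By this we mean that $G$ is a simply connected
semisimple group over $\Q$, none of whose $\Q$-simple factors is compact over
$\R$, and that $D$ is the symmetric space of $G(\R)$, equipped with an invariant
complex structure. Fix a compact open subgroup $K^p\subseteq G(\Af^p)$ and put
$\Gamma=G(\Q)\cap K^p$. For $K\subseteq G(\Q_p)$ compact open, let $X_K$ be the
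variety $(\Gamma\cap K)\backslash D$, viewed as a rigid space over $C$. The limit
$X_\infty=\lim_K X_K$ is a diamond over $C$, with
\[
X_\infty(C)=\Gamma\backslash\big(D\times G(\Q_p)\big).
\]
It is known to be perfectoid in many cases \cite{Sch15,HJ}, and then its
morphisms are the usual morphisms of perfectoid spaces. It carries a projection
and a period map:
\[
\xymatrix{ & X_\infty \ar[ld]_{\pi_K}\ar[rd]^{\pi_{HT}} & \\ X_K && \FL }
\]
Let $\g$ be the Lie algebra of $G$. For $z\in X_\infty(C)$, let
$\n_z\subseteq\g_C$ be the nilradical of the parabolic subalgebra $\pi_{HT}(z)$.

Let $(G',D',K'^p)$ be a second such triple. Suppose we are given
\begin{itemize}
\item a homomorphism $h:G\to G'$ over $\Q$ with $h(K^p)\subseteq K'^p$,
\item a holomorphic map $\phi:D\to D'$, equivariant for $h:G(\R)\to G'(\R)$,
\item an element $g\in G'(\Q_p)$.
\end{itemize}
The formula $[x,a]\mapsto[\phi(x),h(a)g]$ defines algebraic maps at finite level
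\cite{Bor}, and so a morphism $X_\infty\to X'_\infty$. We call these morphisms
\emph{modular}.

\begin{thm}\label{thm-main}
\begin{enumerate}
\item Assume that no $\Q$-simple factor of $G$ is $\SL_2/\Q$. A morphism
$f:X_\infty\to X'_\infty$ over $C$ is modular in each of the following cases:
\begin{enumerate}
\item[(a)] $G(\R)$ has no compact factor;
\item[(b)] $\bigcap_{z\in X_\infty(C)}\n'_{f(z)}=0$, as happens when
$\pi_{HT}\circ f$ has Zariski dense image on $C$-points;
\item[(c)] $D'$ is a complex ball.
\end{enumerate}
\item Let $G=G'=\SL_2$, with tame levels contained in principal congruence
subgroups of level at least $3$. Every non-constant morphism
$X^*_\infty\to X'^*_\infty$ over $C$ between the compactified perfectoid modular
curves is the extension of a modular morphism.
\end{enumerate}
\end{thm}

Condition (a) holds whenever $G$ is $\Q$-simple and $X_K$ is not proper, for
instance for Siegel and Hilbert modular varieties. It puts no restriction on $f$
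or on the target.

\begin{coro}\label{coro-aut}
Assume that neither $G$ nor $G'$ has a factor $\SL_2/\Q$.
\begin{enumerate}
\item If $X_\infty\simeq X'_\infty$ over $C$, then
$(G,D,K^p)\simeq(G',D',K'^p)$.
\item The image of $G(\Q_p)$ in $\mathrm{Aut}_C(X_\infty)$ is a normal subgroup
of finite index.
\item Every isomorphism $X_\infty\simeq X'_\infty$ over $C$ preserves
$\oscr^{sm}$ and $\oscr^{la}$, and lies over an isomorphism $\FL\simeq\FL'$.
\end{enumerate}
The same statements hold for the curves of Theorem \ref{thm-main}(2).
\end{coro}

In particular, the period map and the functor $VB$ of \cite{Pil} can be recovered
from the bare perfectoid curve.

\begin{rem}
At finite level, rigidity of this kind requires higher rank (see \cite{Mok}), and
it is false for modular curves. Theorem \ref{thm-main} has no hypothesis on the
rank, and its proof does not use the superrigidity theorem of Margulis.
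\end{rem}

\begin{ex}
Let $G$ be $\Q$-simple of type $E_6$ or $E_7$, without compact real factor. By
Satake's classification \cite{Sat}, an equivariant holomorphic map from $D$ to a
Siegel space is constant. Hence every morphism from $X_\infty$ to a perfectoid
Siegel variety is constant. So the reduction to the Siegel case used in
\cite{Sch15} remains unavailable for these groups, even through maps that exist
only at infinite level.
\end{ex}

\begin{ex}[\S\ref{sec-example}]\label{ex-exotic}
There is a unitary Shimura curve with
$G(\R)=\mathrm{SU}(1,1)\times\mathrm{SU}(2)$ and a morphism from $X_\infty$ to a
perfectoid Siegel variety of genus $4$ which is not modular. So some hypothesis
such as (a), (b) or (c) is needed.
\end{ex}

\bigskip

We now turn to the analytic result behind Theorem \ref{thm-main}. Let $Z$ be a
smooth connected rigid space over $C$, and let $\tilde Z\to Z$ be a connected
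pro-\'etale torsor under a compact $p$-adic Lie group $K$ with Lie algebra $\kk$.
Geometric Sen theory attaches a subspace $\mathfrak a_z\subseteq\kk_C$ to each
$z\in\tilde Z(C)$ (see \S\ref{sec-sen}). Let $\mathfrak s\subseteq\kk_C$ be the
sum of these subspaces.

We say that a smooth, separated, connected rigid space $Y$ is
\emph{seminegative} if its tangent bundle becomes a subbundle of a trivial bundle
$\ohat^N$ on some tower of finite \'etale covers of $Y$. Shimura varieties of
small level are seminegative, and so are varieties with globally generated
cotangent bundle.

\begin{thm}\label{thm-la}
Assume that $Z$ is proper and that $Y$ is seminegative. Let $f:\tilde Z\to Y$ be
any morphism over $C$.
\begin{enumerate}
\item The pullback by $f$ of a local function on $Y$ is locally analytic for $K$.
\item These pullbacks are killed by $\mathfrak s$.
\item If $\mathfrak s=\kk_C$, or if $\HH^0(\tilde Z,f^*T_Y)=0$, then $f$ factors
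through a morphism of rigid spaces $\tilde Z/K_0\to Y$ for some open subgroup
$K_0\subseteq K$.
\end{enumerate}
\end{thm}

Sen theory enters the proof of Theorem \ref{thm-main} twice. On the target, it
embeds the tangent bundle in a trivial bundle. Together with a maximum principle,
this shows that a morphism close to $f$ is an analytic function of its value at
one point. The translates of $f$ by $K$ therefore move in a finite-dimensional
family, and this forces $f$ to be locally analytic. On the source, the
differential equation says that the derivative of $f$ along
$\xi\in\mathfrak a_z$ vanishes at $z$. By the maximum principle it vanishes
everywhere. Once $f$ has been brought down to finite level, complex Hodge theory
identifies it.

Several ideas are borrowed. The reduction to finite dimension is modelled on the
method of Kuranishi and Douady \cite{Dou}. The description of infinitesimal
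deformations by constant vectors is a $p$-adic counterpart of an argument of
Faltings \cite{Fal}. The passage from continuity to analyticity uses Poonen's
interpolation of iterates \cite{Poo}.

\subsection{What is left open}
We do not classify the non-modular morphisms that can occur when $G(\R)$ has a
compact factor. We expect them to be related to the exotic Hecke correspondences
of \cite{XZ}, but prove nothing in that direction. We also do not treat sources
with a factor $\SL_2/\Q$, apart from Theorem \ref{thm-main}(2).

\section{Towers and Sen operators}

\subsection{Notation}\label{sec-not}
All spaces and morphisms are over $C$, and all radii lie in $|C^\times|$. We
regard rigid spaces as diamonds. This is fully faithful on smooth spaces
\cite[Prop.~10.2.3]{SW}. We write $\ohat$ for the completed structure sheaf.

A \emph{tower} over a smooth connected rigid space $Z$ is the limit
$\tilde Z=\lim_n Z_n$ of a sequence of connected finite \'etale Galois covers.
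The sequence may be constant. A tower is connected, and its quasi-compact open
subsets come from finite level. For such an open subset $U$ and $s\in\ohat(U)$,
put
\[
\|s\|=\sup_{z\in U(C)}|s(z)|.
\]

\begin{lem}\label{lem-banach}
\begin{enumerate}
\item The norm $\|\cdot\|$ makes $\ohat(U)$ a Banach algebra of countable type
over $C$. Sections of norm $<1$ lie in $\ohat^+(U)$.
\item Two morphisms from $\tilde Z$ to a separated rigid space are equal if they
agree on $C$-points.
\end{enumerate}
Both statements remain true if the $Z_n$ are not connected.
\end{lem}

\begin{proof}
Adjoining $p$-power roots of toric coordinates gives a finite pro-\'etale cover
of $U$ by affinoid perfectoids $\mathrm{Spa}(R_i,R_i^+)$ \cite[\S4]{Sch13}. Each
$R_i$ is the completion of a countable union of reduced affinoid algebras along
finite \'etale covers. So it has countable type, and its spectral norm is the
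supremum over $C$-points. By the sheaf property, $\ohat(U)$ is a closed
subalgebra of $\prod R_i$. This gives (1). For (2), the pullbacks of local
equations of the diagonal have norm zero.
\end{proof}

\subsection{A maximum principle}

\begin{lem}\label{lem-max}
Assume that $Z$ is proper. Let $(U_i)$ be a finite cover of $\tilde Z$ by
quasi-compact open subsets. Let $s_i\in\ohat(U_i)$ satisfy
$\|s_i-s_j\|\le\epsilon$ on $U_i\cap U_j$ for all $i,j$. Then
\[
|s_i(z)-s_j(z')|\le\epsilon
\quad\text{for all } i,j,\ z\in U_i(C),\ z'\in U_j(C).
\]
In particular $\ohat(\tilde Z)=C$.
\end{lem}

\begin{proof}
Let $\epsilon'>\epsilon$ lie in $|C^\times|$. After scaling we may assume that
$\|s_i\|<1$ and that $\epsilon'=|p^m|$ with $m\ge1$. The $s_i$ then glue to an
element $s$ of
\[
\HH^0(\tilde Z,\ohat^+/p^m)
=\varinjlim_n\HH^0(Z_{n,\text{\'et}},\oscr^+/p^m).
\]
By the primitive comparison theorem \cite[Thm.~5.1]{Sch13} and induction on $m$,
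the map from $\ocal_C/p^m$ to each term of the colimit is an almost isomorphism.
So $\delta s$ is constant for every $\delta\in C$ with $|\delta|<1$. This gives
$|\delta|\,|s_i(z)-s_j(z')|\le\epsilon'$. Let $|\delta|$ tend to $1$ and
$\epsilon'$ to $\epsilon$.
\end{proof}

\subsection{The geometric Sen operator}\label{sec-sen}
Suppose that $\tilde Z\to Z$ is a torsor under a compact $p$-adic Lie group $K$.
The group acts on the right on $\tilde Z$, and on functions by $(ks)(z)=s(zk)$.
We fix a basis of $\Z_p(1)$.

\begin{thm}[{\cite[Thm.~1.0.4 and the corollary following it]{RC1}}]
\label{thm-sen}
There is a $K$-equivariant $\ohat$-linear map
$\theta:T_Z\otimes\ohat\to\kk\otimes_{\Q_p}\ohat$ on $\tilde Z$, functorial in
the torsor. Let $\mathfrak a_z\subseteq\kk_C$ be its image at
$z\in\tilde Z(C)$. If $s$ is a locally analytic section of $\ohat$ near $z$, then
$(\xi s)(z)=0$ for all $\xi\in\mathfrak a_z$.
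\end{thm}

By equivariance, $\mathfrak s=\sum_z\mathfrak a_z$ is stable under $K$. It is
therefore an ideal of $\kk_C$.

\subsection{Shimura varieties}

\subsubsection{The Sen operator of a Shimura variety}
From now on, levels $K$ at $p$ are taken small enough for $\Gamma\cap K$ to be
neat. By strong approximation \cite[Thm.~7.12]{PR}, the group $\Gamma\cap K$ is
dense in $K^p\times K$. Hence it is Zariski dense in $G$, and $X_\infty\to X_K$
is a connected $K$-torsor.

\begin{thm}[{\cite[\S1.1]{RC2}; \cite{Pan,Pil} for modular curves}]
\label{thm-RC}
The map $\theta$ identifies $T_{X_K}\otimes\ohat$ with the subbundle
$\pi_{HT}^*\n^0$ of $\g\otimes\ohat$, where $\n^0$ is the universal nilradical on
$\FL$. In particular $\mathfrak a_z=\n_z$, and $X_K$ is seminegative.
\end{thm}

The reference treats full Shimura data. To get the connected statement, map
$X_\infty$ to the tower of the adjoint datum. This map is equivariant and \'etale
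at small finite levels, so the functoriality of $\theta$ applies.

The simple factors of $\g_C$ correspond to those of $\g_\R$. The Hodge
cocharacter is trivial exactly on the compact ones. Thus $\n_z$ has non-zero
projection exactly on the non-compact factors.

\subsubsection{Modular morphisms}
The group $\Gamma'$ acts on triples by
$\gamma(h,\phi,g)=(\gamma h\gamma^{-1},\gamma\phi,\gamma g)$. This action does
not change the associated morphism.

\begin{lem}\label{lem-unique}
If two modular morphisms agree on the fibre of $\pi_K$ over one $C$-point, their
triples lie in the same $\Gamma'$-orbit. In particular the morphisms are equal.
\end{lem}

\begin{proof}
The fibre has the form $\{[x,k]:k\in K\}$. Use the equality at $k=1$ and act by
$\Gamma'$ to arrange that $\phi_1(x)=\phi_2(x)$ and $g_1=g_2$. Small open
subgroups of $G'(\Q_p)$ act freely on $X'_\infty(C)$, so $h_1(k)=h_2(k)$ for $k$
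near $1$. Hence $h_1=h_2$. Since $G(\R)$ acts transitively on $D$, we also get
$\phi_1=\phi_2$.
\end{proof}

\subsubsection{Compactified modular curves}\label{sec-cusps}
Let $X^*_\infty=\lim_K X_K^*$ be as in Theorem \ref{thm-main}(2). It is a
connected component of Scholze's perfectoid modular curve \cite[\S3]{Sch15}. It
has a basis of affinoid perfectoid open subsets which come from finite level and
on which the functions of finite level are dense.

So Lemma \ref{lem-banach} holds for $X_\infty^*$. Moreover, in computing
$\|\cdot\|$ we may omit the points lying over any given finite subset of some
$X_K^*(C)$, because this is true at finite level. Lemma \ref{lem-max} also holds:
refine the cover, approximate the $s_i$ by functions of finite level, and apply
the lemma to the constant tower over a curve $X_K^*$.

\section{Morphisms from a proper tower}\label{sec-proper}

In this section we prove Theorem \ref{thm-la}. We fix $f:\tilde Z\to Y$ as in its
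statement and put $r=\dim Y$. Let $\B_\rho$ be the closed polydisc of radius
$\rho$ and dimension $r$.

\subsection{Coordinates}
Choose a finite cover $(U_i)$ of $\tilde Z$ by quasi-compact open subsets. We
arrange that $f(U_i)$ lies in an affinoid $W_i\subseteq Y$ with an \'etale map
$y_i:W_i\to\mathbb A^r$. Put $U_{ij}=U_i\cap U_j$ and $W_{ij}=W_i\cap W_j$. Fix a
point $z_0\in U_1(C)$.

The map
\[
W_i\times W_i\to W_i\times\mathbb A^r,\qquad (w,w')\mapsto(w,\,y_i(w')-y_i(w))
\]
is \'etale, and the diagonal is a section of it over $W_i\times\{0\}$. By
Hensel's lemma, this section extends to $W_i\times\B_\rho$ for small $\rho$.
Write the extension as $(w,t)\mapsto(w,e_i(w,t))$. It is an open immersion, and
\[
e_i(w,0)=w,\qquad y_i(e_i(w,t))=y_i(w)+t.
\]
Decrease $\rho$ so that $e_i(W_{ij}\times\B_\rho)\subseteq W_j$ for all $i,j$. On
$W_{ij}\times\B_\rho$ we then have an expansion
\[
y_j(e_i(w,t))-y_j(w)=J_{ij}(w)\,t+Q_{ij}(w,t).
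\]
Here $J_{ij}$ is the Jacobian matrix of $y_j$ with respect to $y_i$, and $Q_{ij}$
has only terms of degree at least $2$ in $t$. We pull back the coefficients of
$J_{ij}$ and $Q_{ij}$ by $f$, so that they lie in $\ohat(U_{ij})$.

Consider the Banach spaces
\[
E=\prod_i\ohat(U_i)^r,\qquad F=\prod_{i,j}\ohat(U_{ij})^r.
\]
For $s\in E$ put $\partial s=(s_j-J_{ij}s_i)_{i,j}\in F$. If $\|s\|\le\rho$, put
also $Q(s)=(Q_{ij}(s_i))_{i,j}\in F$. The coordinates $y_i$ trivialize $f^*T_Y$
on $U_i$, and $\partial$ is the \v Cech differential of this bundle. In
particular $\ker\partial=\HH^0(\tilde Z,f^*T_Y)$.

We say that a morphism $f':\tilde Z\to Y$ \emph{has coordinates} $s\in E$ if
$\|s\|<\rho$ and $f'=e_i(f,s_i)$ on each $U_i$. In that case
$s_i=y_i\circ f'-y_i\circ f$. Comparing two charts gives
\begin{equation}\label{eq-glue}
\partial s=Q(s).
\end{equation}

\subsection{The linear estimate}

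\begin{prop}\label{prop-linear}
There is a constant $c$ such that
\[
\|s\|\le c\,\max\big(\|\partial s\|,\,|s_1(z_0)|\big)\qquad\text{for all }s\in E.
\]
Consequently, a global section of $f^*T_Y$ which vanishes at one $C$-point is
zero.
\end{prop}

\begin{proof}
Let $\tilde Y=\lim_nY_n$ be a tower carrying a locally split injection
$\iota:T_Y\otimes\ohat\to\ohat^N$. The preimage of $W_i$ in $\tilde Y$ is
quasi-compact. So there is a constant $c_1$ with
\[
c_1^{-1}|v|\le|\iota_y(v)|\le c_1|v|
\]
for all $C$-points $y$ of this preimage and all tangent vectors $v$, written in
the coordinates $y_i$.

Each finite \'etale cover $\tilde Z\times_YY_n$ of $\tilde Z$ comes from finite
level \cite[Prop.~11.23]{Sch17}. So there is a tower $\tilde Z'$ over $Z$ which
dominates $\tilde Z$ and splits all these covers. An inverse limit of non-empty
finite sets is non-empty, hence $f$ lifts to a morphism $\tilde Z'\to\tilde Y$.

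Apply Lemma \ref{lem-max} on $\tilde Z'$ to the components of the sections
$\iota(s_i)$. On overlaps they differ by at most $c_1\|\partial s\|$. At a point
above $z_0$, the value of $\iota(s_1)$ has norm at most $c_1|s_1(z_0)|$. Since
$\tilde Z'(C)\to\tilde Z(C)$ is surjective, the estimate holds with $c=c_1^2$.
The last assertion follows because $z_0$ can be any $C$-point.
\end{proof}

\subsection{Nearby morphisms}
For a Banach space $V$ and a radius $\sigma$, let $V\langle t\rangle_\sigma$ be
the space of power series in $t=(t_1,\dots,t_r)$ with coefficients in $V$ which
converge on $\B_\sigma$. We give it the Gauss norm.

\begin{prop}\label{prop-nearby}
There are a radius $\sigma<\rho$ and a series $\Phi\in E\langle t\rangle_\sigma$
with the following property. If a morphism $\tilde Z\to Y$ has coordinates $s$
with $\|s\|\le\sigma$, then $s=\Phi(s_1(z_0))$.
\end{prop}

\begin{proof}
By Proposition \ref{prop-linear}, the map $s\mapsto(\partial s,s_1(z_0))$ is a
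closed embedding of $E$ in $F\times C^r$. In a Banach space of countable type,
every closed subspace has a closed complement \cite[Prop.~10.5]{NFA}. So there
are linear maps $P_1:F\to E$ and $P_2:C^r\to E$, both of norm at most some
$B\ge1$, such that
\[
s=P_1(\partial s)+P_2(s_1(z_0))\qquad\text{for all }s\in E.
\]
By \eqref{eq-glue}, the coordinates $s$ of a morphism are a fixed point of
\[
\Psi_t(s)=P_1Q(s)+P_2(t),\qquad\text{where }t=s_1(z_0).
\]

The series $Q_{ij}$ have no terms of degree $0$ or $1$. So there is a constant
$A$ such that, for $\rho_1\le\rho$ and $\|s\|,\|s'\|\le\rho_1$,
\[
\|Q(s)-Q(s')\|\le A\rho_1\|s-s'\|.
\]
The same inequality holds for $s,s'\in E\langle t\rangle_\sigma$, since it only
uses that the norms are submultiplicative.

Choose $\rho_1<\rho$ with $AB\rho_1<1$, and $\sigma$ with $B\sigma\le\rho_1$. For
$|t|\le\sigma$, the map $\Psi_t$ is a contraction of the ball of radius $\rho_1$
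in $E$. Now treat $t$ as a variable and let $P_1$ act on coefficients. The same
formula then defines a contraction of the ball of radius $\rho_1$ in
$E\langle t\rangle_\sigma$. Let $\Phi$ be its fixed point. For each
$t\in\B_\sigma(C)$, the value $\Phi(t)$ is the unique fixed point of $\Psi_t$ of
norm at most $\rho_1$. The proposition follows.
\end{proof}

\subsection{Local analyticity}\label{sec-la}
For $k\in K$ put $f_k(z)=f(zk)$. Let $K_0$ be an open subgroup which stabilizes
every $U_i$. Consider the morphism
\[
U_i\times K_0\to W_i\times W_i,\qquad(z,k)\mapsto(f(z),f(zk)).
\]
It sends $U_i\times\{1\}$ to the diagonal, and the image of $W_i\times\B_\sigma$
is an open neighbourhood of the diagonal. As $U_i$ is quasi-compact, we can
shrink $K_0$ so that each $f_k$ with $k\in K_0$ has coordinates $s(k)$ of norm at
most $\sigma$. Put
\[
t(k)=s(k)_1(z_0)=y_1(f(z_0k))-y_1(f(z_0)).
\]
This is a continuous function of $k$. Proposition \ref{prop-nearby} gives
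\begin{equation}\label{eq-orbit}
s(k)=\Phi(t(k)).
\end{equation}

\begin{lem}\label{lem-analytic}
The function $t:K_0\to\B_\sigma(C)$ is analytic near $1$.
\end{lem}

\begin{proof}
For $l\in K_0$, define $T_l\in C^r\langle t\rangle_\sigma$ by
\[
T_l(t)=t+t(l)+\Phi(t)_1(z_0l)-\Phi(t)_1(z_0).
\]
Let $k\in K_0$. By \eqref{eq-orbit} we have $\Phi(t(k))_1(z_0)=t(k)$ and
\[
\Phi(t(k))_1(z_0l)=y_1(f(z_0lk))-y_1(f(z_0l))=t(lk)-t(l).
\]
Therefore
\begin{equation}\label{eq-T}
t(lk)=T_l(t(k)).
\end{equation}

The terms of the series $\Phi$ tend to zero, and each coefficient is continuous
on the orbit $z_0K_0$. So $T_l$ tends to the identity in the Gauss norm as $l$
tends to $1$. Shrink $K_0$ to a uniform pro-$p$ group on which
$\|T_l-\mathrm{id}\|\le|p^2|\sigma$, and rescale $t$ so that $\sigma=1$.

We now follow \cite{Poo}. The operator $\Delta(\varphi)=\varphi\circ T_l-\varphi$
maps $\ocal_C\langle t\rangle$ into $p^2\ocal_C\langle t\rangle$. For an integer
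$n\ge0$, the $n$-th iterate of $T_l$ is
\[
T_l^n(t)=\sum_{m\ge0}\binom nm\Delta^m(t).
\]
Since $|p^{2m}/m!|\le|p^m|$, the right side converges in
$\ocal_C\langle n,t\rangle^r$.

Let $l_1,\dots,l_d$ be an ordered basis of $K_0$, so that
$(n_1,\dots,n_d)\mapsto l_1^{n_1}\cdots l_d^{n_d}$ is an analytic chart
$\Z_p^d\to K_0$. For integers $n_i\ge0$, equation \eqref{eq-T} gives
\[
t(l_1^{n_1}\cdots l_d^{n_d})=T_{l_1}^{n_1}\circ\cdots\circ T_{l_d}^{n_d}(0).
\]
The right side is given by an element of
$\ocal_C\langle n_1,\dots,n_d\rangle^r$. By continuity, this series represents
$t$ on all of $\Z_p^d$.
\end{proof}

By \eqref{eq-orbit}, the map $k\mapsto s(k)\in E$ is analytic near $1$. For a
function $\varphi$ on $W_i$ we have
\begin{equation}\label{eq-phi}
k(\varphi\circ f)=(\varphi\circ e_i)(f,s(k)_i).
\end{equation}
So $\varphi\circ f$ is a locally analytic vector of $\ohat(U_i)$. Any affinoid
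chart of $Y$ can be included among the $W_i$. This proves Theorem
\ref{thm-la}(1).

\subsection{End of the proof}
For $\xi\in\kk_C$, put $\xi f=(\xi(y_i\circ f))_i\in E$. This is the derivative
of $s(k)$ at $k=1$ along $\xi$. Differentiating \eqref{eq-glue} at $k=1$ gives
$\partial(\xi f)=0$. We obtain a $C$-linear map
\[
\kk_C\to\HH^0(\tilde Z,f^*T_Y),\qquad\xi\mapsto\xi f.
\]
Let $\xi\in\mathfrak a_z$. By Theorem \ref{thm-sen}, the section $\xi f$ vanishes
at $z$. By Proposition \ref{prop-linear} it is zero. Hence $\xi f=0$ for all
$\xi\in\mathfrak s$. With \eqref{eq-phi}, this proves (2).

Under either hypothesis of (3), we get $\xi f=0$ for all $\xi\in\kk$. The vectors
$y_i\circ f$ are then locally analytic and killed by $\kk$, so they are fixed by
an open subgroup $K_0$. Thus $s(k)=0$ and $f_k=f$ for $k\in K_0$. By Lemma
\ref{lem-banach}(2), the two pullbacks of $f$ to $\tilde Z\times K_0$ agree. So
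$f$ descends to the smooth rigid space $\tilde Z/K_0$. This proves (3). \qed

\begin{rem}\label{rem-cusps}
Let $\tilde Z$ be a compactified modular curve $X^*_\infty$, and assume that the
cotangent bundle of $Y$ is globally generated. Then we may take $\tilde Y=Y$ and
$\tilde Z'=\tilde Z$ in Proposition \ref{prop-linear}. By \S\ref{sec-cusps}, the
arguments above show that $f$ is locally analytic. They also show that $f$ is
invariant under an open subgroup if $\HH^0(\tilde Z,f^*T_Y)=0$. Neither assertion
uses Theorem \ref{thm-sen} or the freeness of the action.
\end{rem}

\section{Morphisms between Shimura varieties}

Fix a small level $K$. We call a smooth connected algebraic curve
$Z\subseteq X_K$ \emph{full} if $\pi_1(Z(\C))\to\pi_1(X_K(\C))$ is surjective.
For a full curve, the preimage $\hat Z$ of $Z(\C)$ in $D$ is connected. The
preimage $Z_\infty$ of $Z$ in $X_\infty$ is then a connected $K$-torsor over $Z$.

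\subsection{Complete curves}

\begin{lem}\label{lem-curves}
Assume that $G$ has no factor $\SL_2/\Q$. Every finite set $S\subseteq X_K(C)$
lies on a full projective curve $Z$. If $G(\R)$ has no compact factor, we can
choose $Z$ so that the torsor $Z_\infty\to Z$ has $\mathfrak s=\g_C$.
\end{lem}

\begin{proof}
We may assume that $S$ is not empty. By the hypothesis on $G$, the boundary of
the minimal compactification $X_K^*$ is empty or has codimension at least $2$
\cite[Prop.~3.15]{BB}. If $d=\dim X_K$ equals $1$, take $Z=X_K$.

Otherwise, consider the hypersurface sections of $X_K^*$ of a fixed large degree
which contain $S$. They embed $X_K^*\setminus S$ in a projective space, and their
differentials span the cotangent space at each point of $S$. So $d-1$ general
members meet in a smooth projective curve $Z\supseteq S$ which avoids the
boundary. Its tangent line at a given point of $S$ is general. By
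\cite[Thm.~1.1]{FL}, the curve $Z\setminus S$ is irreducible and its fundamental
group surjects onto that of $X_K\setminus S$. Hence $Z$ is full.

Let $z\in Z_\infty(C)$ lie over a point of $S$. By functoriality,
$\mathfrak a_z$ is the image of the tangent line of $Z$ under the isomorphism of
Theorem \ref{thm-RC}. So it is a general line in $\n_z$. If there is no compact
factor, such a line has non-zero projection on every simple factor of $\g_C$. The
ideal $\mathfrak s$ is then all of $\g_C$.
\end{proof}

\subsection{Equivariant holomorphic maps}
The next lemma is a standard consequence of the theorem of the fixed part. We
include the proof.

\begin{lem}\label{lem-hodge}
Let $Z$ be a full curve, $h:G\to G'$ a homomorphism over $\Q$, and
$K_0\subseteq K$ an open subgroup. Let $\phi:\hat Z\to D'$ be a holomorphic map
which is equivariant, through $h$, for $\Gamma_0=\Gamma\cap K_0$. Then $\phi$
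extends to a $G(\R)$-equivariant holomorphic map $D\to D'$.
\end{lem}

\begin{proof}
For $x\in D$, let $H_x\in\g_\R$ be the element which centralizes the stabilizer
of $x$ and acts on $T_xD$ as the complex structure. The map $x\mapsto H_x$
identifies $D$ with an adjoint orbit. The eigenspaces of $\ad\,H_x$ give the
Hodge decomposition of $\g_\C$ at $x$. Define $H'_y$ for $y\in D'$ in the same
way. We write $h$ also for the map $\g\to\g'$, and we put
\[
R_x=H'_{\phi(x)}-h(H_x)\in\g'_\R\qquad(x\in\hat Z).
\]

Both $\g$ and $\g'$ define polarizable integral variations of Hodge structure on
the algebraic curve $\Gamma_0\backslash\hat Z$. By the theorem of the fixed part
\cite[Thm.~7.22]{Schmid}, the Hodge components of a flat global section of such a
variation are flat.

First apply this to the section $h$ of $\mathrm{Hom}(\g,\g')$. We find that
\[
u=\ad\,H'_{\phi(x)}\circ h-h\circ\ad\,H_x:\ \xi\mapsto[R_x,h\xi]
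\]
is independent of $x$ and invariant under $\Gamma_0$. By Zariski density it is
$\g$-equivariant. The Jacobi identity and equivariance give
\[
u([\xi,\zeta])=[u\xi,h\zeta]+[h\xi,u\zeta]=2u([\xi,\zeta]).
\]
As $\g=[\g,\g]$, we get $u=0$. So each $R_x$ centralizes $h(\g)$.

Next fix $x'\in\hat Z$. The vector $R_{x'}$ is a flat global section of $\g'$.
Hence $[H'_{\phi(x)},R_{x'}]=[R_x,R_{x'}]$ is independent of $x$. It vanishes at
$x=x'$, so the $R_x$ commute with one another.

Each $R_x$ is the difference of two commuting semisimple elements, whose
eigenvalues on $\g'_\C$ do not depend on $x$. So the operators $\ad\,R_x$ can be
diagonalized simultaneously, with entries in a fixed finite set. Since $\hat Z$
is connected, $R_x$ is a constant $R$.

For any $x\in D$, define $\phi(x)$ by $H'_{\phi(x)}=h(H_x)+R$. The right side is
$G(\R)$-equivariant in $x$, and it lies in the orbit $D'$ when $x\in\hat Z$. So
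it lies in $D'$ for all $x$. The resulting map is holomorphic because $h$
intertwines $\ad\,H_x$ and $\ad\,H'_{\phi(x)}$.
\end{proof}

\begin{prop}\label{prop-modular}
Let $Z$ be a full curve and $f:Z_\infty\to X'_\infty$ a morphism. Assume that for
every small $K'$, the map $\pi_{K'}\circ f$ factors through an algebraic morphism
$Z_\infty/K_0\to X'_{K'}$, for some open subgroup $K_0$ depending on $K'$. Then
$f$ is the restriction of a modular morphism.
\end{prop}

\begin{proof}
Fix $K'$ and a corresponding $K_0$. As $X'_\infty\to X'_{K'}$ is a $K'$-torsor,
there is a continuous map $\eta:|Z_\infty|\times K_0\to K'$ with
$f(zk)=f(z)\eta(z,k)$. Since $Z_\infty$ is connected, $\eta$ does not depend on
$z$. It is therefore a continuous homomorphism $K_0\to K'$.

We now pass to complex points. By hypothesis, $f$ is a limit of holomorphic maps.
Locally, the space $X'_\infty(\C)$ is the product of an open subset of $D'$ with
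a profinite set. It is partitioned into the images of the subsets
$D'\times\{g\}$, each of which maps injectively. As $\hat Z$ is connected, there
are $g\in G'(\Q_p)$ and a holomorphic map $\phi:\hat Z\to D'$ with
$f[x,1]=[\phi(x),g]$. Putting $h_0=g\eta g^{-1}$, we obtain
\begin{equation}\label{eq-formula}
f[x,k]=[\phi(x),h_0(k)g]\qquad(x\in\hat Z,\ k\in K_0).
\end{equation}

For $\gamma\in\Gamma_0=\Gamma\cap K_0$ we have $[\gamma x,\gamma]=[x,1]$. So
\eqref{eq-formula} gives
\[
h_0(\gamma)\in\Gamma',\qquad\phi(\gamma x)=h_0(\gamma)\phi(x).
\]
Since $G$ is simply connected, the derivative of $h_0$ integrates to an algebraic
homomorphism $h:G_{\Q_p}\to G'_{\Q_p}$. Shrink $K_0$ so that $h=h_0$ on $K_0$.

Then $h$ maps the Zariski dense subgroup $\Gamma_0\subseteq G(\Q)$ into
$G'(\Q)$, so it is defined over $\Q$. As $\Gamma_0$ is dense in $K^p$ and
$h(\Gamma_0)\subseteq K'^p$, we have $h(K^p)\subseteq K'^p$. By Lemma
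\ref{lem-hodge}, the map $\phi$ extends to $D$. So $(h,\phi,g)$ defines a modular
morphism. Every point of $Z_\infty(C)$ has the form $[x,k]$ with $x\in\hat Z$ and
$k\in K_0$. We conclude by \eqref{eq-formula} and Lemma \ref{lem-banach}(2).
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}

\subsubsection{Cases (a) and (b)}
We first justify the clause in (b). The set of points of $\FL'$ whose nilradical
contains a given vector is Zariski closed. The intersection of all the
nilradicals is a nilpotent ideal of $\g'_C$, so it is zero. Hence the nilradicals
of a Zariski dense set of points already have zero intersection.

Fix a non-empty finite set $S\subseteq X_K(C)$. In case (b), we take it to
contain the images of points $z_1,\dots,z_m$ with $\bigcap_j\n'_{f(z_j)}=0$. Let
$x\in X_K(C)$. By Lemma \ref{lem-curves}, there is a full projective curve $Z$
through $S\cup\{x\}$. In case (a), we choose it with $\mathfrak s=\g_C$.

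Let $K'$ be a small level, and put $Y=X'_{K'}$ and
$\bar f=\pi_{K'}\circ f|_{Z_\infty}$. The space $Y$ is seminegative by Theorem
\ref{thm-RC}.

In case (b) we have $\HH^0(Z_\infty,\bar f^*T_Y)=0$. Indeed, $\theta$ turns a
global section into a $\g'_C$-valued function on $Z_\infty$. This function is
constant by Lemma \ref{lem-max}, and its value lies in every $\n'_{f(z_j)}$.

So in both cases Theorem \ref{thm-la}(3) applies, and $\bar f$ factors through a
projective curve $Z_\infty/K_0$. The resulting map is algebraic by GAGA. By
Proposition \ref{prop-modular}, $f$ agrees on $Z_\infty$ with a modular morphism
$f_x$.

All the $f_x$ agree on the fibres over $S$. By Lemma \ref{lem-unique} they are
one and the same morphism. It agrees with $f$ on every $C$-point, so it equals
$f$ by Lemma \ref{lem-banach}(2).

\subsubsection{Case (c)}
If $D'$ is a ball, then $\FL'$ is a projective space $\mathbb P(V)$. The
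nilradical at a line $\ell$ is $\mathrm{Hom}(V/\ell,\ell)$, so the nilradicals at
two distinct points meet in zero. Thus (b) holds unless $\pi_{HT}\circ f$ is
constant.

Suppose that it is constant. By Theorem \ref{thm-RC}, the canonical bundle of
$X'_{K'}$ pulls back to a trivial bundle on $X_\infty$. Pluricanonical forms
embed $X'_{K'}$ in a projective space \cite{BB}. Their pullbacks are constant on
$Z_\infty$ for every full projective curve $Z$, by Lemma \ref{lem-max}. Any two
points of $X_K$ lie on such a curve. So $\pi_{K'}\circ f$ is constant for every
$K'$. Hence $f$ is constant, and it is modular with $h$ trivial.

\subsubsection{Modular curves}
Let $f:X^*_\infty\to X'^*_\infty$ be non-constant. For every small enough $K'$,
the curve $Y=X'^*_{K'}$ has genus at least $2$ and $\bar f=\pi_{K'}\circ f$ is
non-constant. As $X_\infty^*$ is connected, $\bar f$ takes infinitely many values
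on $C$-points.

A basis of $\HH^0(Y,\Omega^1)$ embeds $T_Y$ in a trivial bundle. The fibre of
$T_Y$ at $y$ becomes the line given by the canonical map at $y$, and the
canonical map is finite. A global section of $\bar f^*T_Y$ is therefore a
constant vector lying on two distinct lines, so it is zero. By Remark
\ref{rem-cusps}, $\bar f$ is invariant under an open subgroup $K_0$. Shrink $K_0$
so that the open sets $U_i$ of \S\ref{sec-proper} come from $X^*_{K_0}$.

Away from the cusps, $\bar f$ descends to a morphism $X_{K_0}\to Y$. Near each
cusp this morphism takes values in one of the affinoids $W_i$. It is thus given
by bounded functions, and it extends over the cusp. By GAGA we get a non-constant
algebraic map $X^*_{K_0}\to Y$. Its pullback to $X_\infty^*$ is $\bar f$, by
\S\ref{sec-cusps}.

Fix one such pair $(K_0,K')$ and take $K=K_0$. Let $Z\subseteq X_K$ be the
complement of the finitely many points sent to cusps of $Y$. It is a full curve,
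and $f$ maps $Z_\infty$ into $X'_\infty$. By Proposition \ref{prop-modular}, $f$
agrees on $Z_\infty$ with a modular morphism. The latter extends to the
compactifications. By \S\ref{sec-cusps}, the extension equals $f$. \qed

\subsection{Automorphisms}
We prove Corollary \ref{coro-aut}. Let $f:X_\infty\to X'_\infty$ be an
isomorphism. The image of $\pi_{HT}$ is stable under an open subgroup of
$G'(\Q_p)$, so it is Zariski dense. Hence $f$ satisfies (b), and so does
$f^{-1}$. Both are modular. Apply Lemma \ref{lem-unique} to their two composites.
It shows that $h$ is an isomorphism with $h(K^p)=K'^p$, and that $\phi$ is
biholomorphic. This gives (1).

We have $f(zk)=f(z)\eta(k)$ with $\eta=g^{-1}hg$. So $f$ preserves smooth and
locally analytic sections. By functoriality of $\theta$, the derivative of $\eta$
maps $\n_z$ onto $\n'_{f(z)}$. A parabolic subalgebra is the normalizer of its
nilradical, so $f$ lies over the isomorphism $\FL\to\FL'$ induced by $\eta$. This
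gives (3).

For (2), let $N$ be the group of $\Q$-automorphisms of $G$ which preserve $K^p$.
By Lemma \ref{lem-unique}, the assignment $f\mapsto h$ defines a homomorphism
$\mathrm{Aut}_C(X_\infty)\to N/\mathrm{Int}(\Gamma)$. The only
$G(\R)$-equivariant self-map of $D$ is the identity, so the kernel is the image
of $G(\Q_p)$. The normalizer of $K^p$ in $G^{ad}(\Af^p)$ is compact and open.
Thus $N\cap G^{ad}(\Q)$, which has finite index in $N$, is $\{p\}$-arithmetic.
The image of $\Gamma$ is $\{p\}$-arithmetic as well \cite[Thm.~5.9]{PR}. So
$N/\mathrm{Int}(\Gamma)$ is finite.

For compactified modular curves, use Theorem \ref{thm-main}(2) in place of (b).
The compatibility with the period maps extends over the cusps by
\S\ref{sec-cusps}. \qed

\subsection{A morphism which is not modular}\label{sec-example}
We construct Example \ref{ex-exotic}. Let $L$ be a quartic CM field with real
subfield $L^+$. Take a hermitian plane over $L$ with signatures $(1,1)$ and
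$(2,0)$. Let $G$ be the restriction of scalars from $L^+$ of its special unitary
group. Assume that $p$ splits completely in $L$, so that
$G(\Q_p)=\SL_2(\Q_p)^2$.

For small $K^p$, the tower $X_\infty$ maps to a curve of PEL type with
hyperspecial level at $p$. This curve has a smooth projective model $\mathcal S$
over $\ocal_C$ (see \cite[\S5]{Kot} for the moduli problem and \cite{Lan} for
properness). The model carries an abelian scheme $A$ of dimension $4$ with a
polarization of degree prime to $p$.

The group $A[p^\infty]$ splits according to the four places of $L$ above $p$. The
two places with signature $(2,0)$ contribute a factor $\mathcal H\times\mathcal
H^\vee$, where $\mathcal H$ is \'etale of height $2$. Let $\mathfrak S$ be the
$p$-adic formal scheme over $\mathcal S$ which classifies isomorphisms
$\mathcal H\simeq(\Q_p/\Z_p)^2$. The Tate module of $A$ is trivialized on
$X_\infty$, so $X_\infty$ maps to the generic fibre of $\mathfrak S$.

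Let $b$ be a non-zero symmetric $2\times2$ matrix with entries in $p^2\ocal_C$.
Let $\mathcal H_b$ be the extension of $(\Q_p/\Z_p)^2$ by $\mu_{p^\infty}^2$ over
$\ocal_C$ with Serre--Tate parameters $\exp(b_{ij})$. It is self-dual, and it is
canonically split modulo $p$. Over $\mathfrak S$, replace the factor
$\mathcal H\times\mathcal H^\vee$ of $A[p^\infty]$ by $\mathcal H_b$. The theorem
of Serre and Tate \cite[Thm.~1.2.1]{Katz} gives a polarized formal abelian scheme
$A_b$ over $\mathfrak S$ with this $p$-divisible group. It is congruent to $A$
modulo $p$ and inherits its level structure.

The Tate module of $A_b$ is constant on $X_\infty$. So $A_b$ defines a morphism
$f:X_\infty\to X'_\infty$, where $X'_\infty$ is a connected Siegel variety of
genus $4$ and infinite level at $p$.

Fix $z\in X_\infty(C)$. Let $k$ vary in the factor $\SL_2(\Z_p)$ which acts on
the trivialization of $\mathcal H$. The fibres of $A_b$ at the points $zk$ are
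deformations of the same abelian variety over $\overline{\mathbb F}_p$. The
logarithms of their parameters are the transforms of $b$ under the symmetric
square representation. No open subgroup of $\SL_2(\Z_p)$ fixes $b$. Distinct
deformations give distinct points of the Siegel variety at finite level. Hence
$\pi_{K'}\circ f$ is not invariant under any open subgroup, and $f$ is not
modular.

This agrees with Theorem \ref{thm-la}. The map $\pi_{K'}\circ f$ is locally
analytic and is killed by the non-compact factor of $\g_C$, but not by the
compact one.

\begin{thebibliography}{RC22b}

\bibitem[BB66]{BB}
W.~L. Baily and A.~Borel, \emph{Compactification of arithmetic quotients of
bounded symmetric domains}, Ann. of Math. (2) \textbf{84} (1966), 442--528.

\bibitem[Bor72]{Bor}
A.~Borel, \emph{Some metric properties of arithmetic quotients of symmetric
spaces and an extension theorem}, J. Differential Geom. \textbf{6} (1972),
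543--560.

\bibitem[Dou66]{Dou}
A.~Douady, \emph{Le probl\`eme des modules pour les sous-espaces analytiques
compacts d'un espace analytique donn\'e}, Ann. Inst. Fourier \textbf{16} (1966),
1--95.

\bibitem[Fal83]{Fal}
G.~Faltings, \emph{Arakelov's theorem for abelian varieties}, Invent. Math.
\textbf{73} (1983), 337--347.

\bibitem[FL81]{FL}
W.~Fulton and R.~Lazarsfeld, \emph{Connectivity and its applications in algebraic
geometry}, Lecture Notes in Math., vol.~862, Springer, 1981, pp.~26--92.

\bibitem[Heu21]{Heu}
B.~Heuer, \emph{Pro-\'etale uniformisation of abelian varieties},
arXiv:2105.12604.

\bibitem[HJ23]{HJ}
D.~Hansen and C.~Johansson, \emph{Perfectoid Shimura varieties and the
Calegari--Emerton conjectures}, J. Lond. Math. Soc. (2) \textbf{107} (2023).

\bibitem[Kat81]{Katz}
N.~Katz, \emph{Serre--Tate local moduli}, Lecture Notes in Math., vol.~868,
Springer, 1981, pp.~138--202.

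\bibitem[Kot92]{Kot}
R.~Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer.
Math. Soc. \textbf{5} (1992), 373--444.

\bibitem[Lan13]{Lan}
K.-W. Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties},
London Math. Soc. Monographs, vol.~36, Princeton University Press, 2013.

\bibitem[Mok87]{Mok}
N.~Mok, \emph{Uniqueness theorems of Hermitian metrics of seminegative curvature
on quotients of bounded symmetric domains}, Ann. of Math. (2) \textbf{125}
(1987), 105--152.

\bibitem[Pan22]{Pan}
L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular
curves}, Forum Math. Pi \textbf{10} (2022), e7.

\bibitem[Pil22]{Pil}
V.~Pilloni, \emph{Faisceaux \'equivariants sur $\mathbb P^1$ et faisceaux
automorphes}, arXiv preprint, 2022.

\bibitem[Poo14]{Poo}
B.~Poonen, \emph{$p$-adic interpolation of iterates}, Bull. Lond. Math. Soc.
\textbf{46} (2014), 525--527.

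\bibitem[PR94]{PR}
V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic
Press, 1994.

\bibitem[RC22a]{RC1}
J.~E. Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid analytic
spaces}, arXiv:2205.02016.

\bibitem[RC22b]{RC2}
J.~E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology},
arXiv:2209.01057.

\bibitem[Sat65]{Sat}
I.~Satake, \emph{Holomorphic imbeddings of symmetric domains into a Siegel
space}, Amer. J. Math. \textbf{87} (1965), 425--461.

\bibitem[Sch73]{Schmid}
W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period
mapping}, Invent. Math. \textbf{22} (1973), 211--319.

\bibitem[Sch02]{NFA}
P.~Schneider, \emph{Nonarchimedean functional analysis}, Springer, 2002.

\bibitem[Sch13]{Sch13}
P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum
Math. Pi \textbf{1} (2013), e1.

\bibitem[Sch15]{Sch15}
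P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties},
Ann. of Math. (2) \textbf{182} (2015), 945--1066.

\bibitem[Sch17]{Sch17}
P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[SW20]{SW}
P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann.
of Math. Studies, vol.~207, Princeton University Press, 2020.

\bibitem[XZ17]{XZ}
L.~Xiao and X.~Zhu, \emph{Cycles on Shimura varieties via geometric Satake},
arXiv:1707.05700.

\end{thebibliography}

\end{document}
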